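# Turán number of any number of disjoint cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $\mathrm{ex}(n,K_{p_1}\cup\dots\cup K_{p_k})$ for all $k$, all $p_1\ge\dots\ge p_k\ge2$ and all $n\ge p_1+\dots+p_k+k^2-3k+1$. For every $k\ge 3$, our formula can fail one step below this bound. The formula holds for every $n$ when $p_k\ge 2k$, and it is never off by more than $\binom{k-1}2$. For cliques of equal size we determine $\mathrm{ex}(n,kK_p)$ for all $n$, $k$ and $p$, which solves the density Hajnal–Szemerédi problem of Allen, Böttcher, Hladký and Piguet. We also prove a conjecture of Kostochka, Peng, Xiang and Zhang.

## 1. Introduction

Let $\mathrm{ex}(n,H)$ be the largest number of edges in an $n$-vertex graph with no copy of $H$. When $H$ is a disjoint union of cliques, it is convenient to pass to the complement. Put $\overline{\mathrm{ex}}(n,H)=\binom n2-\mathrm{ex}(n,H)$. Let $\overline T_{n,m}$ be the $n$-vertex union of $m$ disjoint cliques whose orders differ by at most one, and let $\bar t_{n,m}=e(\overline T_{n,m})$. We use two classical results.

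**Theorem 1** (Turán [12]). *For $n\ge p\ge2$, $\overline{\mathrm{ex}}(n,K_p)=\bar t_{n,p-1}$.*

**Theorem 2** (Erdős and Gallai [5]). *For $n\ge 2k$, $\overline{\mathrm{ex}}(n,kK_2)=\min\{\binom{n-k+1}2,\binom n2-\binom{2k-1}2\}$.*

Erdős [4], Moon [10] and Simonovits [11] studied $kK_p$ when $n$ is large compared with $k$ and $p$. Akiyama and Frankl [1] settled the case $n=kp$. Results for the whole range of $n$ and $k$ have been limited to small $p$. Allen, Böttcher, Hladký and Piguet [2] found $\mathrm{ex}(n,kK_3)$ for all $k$ when $n$ is sufficiently large, and asked for the analogue for larger cliques. Hou, Hu, Liu and Zhang [6] found $\mathrm{ex}(n,kK_4)$ up to an error $O(n)$, conjectured its exact value for large $n$, and proposed $p+1$ candidate classes of extremal graphs for general $p$.

Another line of work fixes the number of cliques. Two cliques were handled by Chen, Lu and Yuan, by Zhang and Yin, by Hu and by Luo; see [8] for these results and for $3K_p$. Kostochka, Peng and Zhang [9] solved the problem for $4K_p$. Most recently, Kostochka, Peng, Xiang and Zhang [8] determined the Turán number and the extremal graphs for three cliques of arbitrary sizes.

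We treat any number of cliques. For $p_1\ge\dots\ge p_k\ge2$, $n\ge p_1+\dots+p_k$ and $1\le m<p_1$, let
$$N_m=n+1-\sum_{i=1}^k\max\{p_i-m,0\},\qquad f=\min_{1\le m<p_1}\bar t_{N_m,m}.$$
Our main results are the following two theorems.

**Theorem 3.** *Let $p_1\ge\dots\ge p_k\ge2$ and $s=n-p_1-\dots-p_k+1\ge1$. Then*
$$f-\binom{k-1}2\le\overline{\mathrm{ex}}(n,K_{p_1}\cup\dots\cup K_{p_k})\le f .$$
*Moreover, $\overline{\mathrm{ex}}(n,K_{p_1}\cup\dots\cup K_{p_k})=f$ in each of the following cases:*

*(a) $s\ge(k-1)(k-2)$;*

*(b) $p_k\ge2k$.*

For $k=3$, condition (a) reads $n\ge p_1+p_2+p_3+1$, which is the range of the main formula in [8]. Both the bound in (a) and the error term are best possible for every $k\ge3$ (see Section 7). For equal sizes we need no restriction.

**Theorem 4.** *Let $k\ge1$, $p\ge2$ and $s=n-kp+1\ge1$. Then $\overline{\mathrm{ex}}(n,kK_p)$ is the smallest of the following numbers:*

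1. *$\bar t_{mk+s,m}$, for $1\le m\le p-1$;*
2. *$\bar t_{n,p-1}-\binom{2k-1}2$, provided that $n>(2k-2)(p-1)$;*
3. *$sn-(p-1)\binom{s+1}2$, provided that $n\ge(p-1)s$.*

The constructions behind these $p+1$ numbers follow [2, 6]; our contribution is the lower bound. The case $p=3$ extends [2] to all $n$, and the case $p=4$ proves the conjecture of [6] on the exact value.

As in [8], a central step is to add one independent set to a family of larger ones. The first assertion below is Conjecture 1 of [8].

**Theorem 5.** *Let $p_1,\dots,p_{k-1}\ge p\ge2$ and $s=n-p_1-\dots-p_{k-1}-p+1\ge1$. Suppose that an $n$-vertex graph $G$ has disjoint independent sets of sizes $p_1,\dots,p_{k-1}$, but not of sizes $p_1,\dots,p_{k-1},p$. Then $e(G)\ge(2k-1)s$. If $s\ge(p-1)(k-1)$, then also $e(G)\ge\bar t_{(p-1)k+s,\,p-1}$.*

We use the recoloring method of Kierstead and Kostochka [7], which was applied to this problem in [8, 9] and to prescribed class sizes by Birken [3]. We replace the discharging of [8, 9] by an induction that deletes whole independent sets. This bounds the degree sums of independent sets in a minimal counterexample, and Theorem 6 shows that such bounds force the required sets to exist.

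Section 2 fixes notation and Section 3 proves Theorem 5. Section 4 contains Theorem 6 and two short lemmas. Theorems 3 and 4 are proved in Sections 5 and 6, and Section 7 discusses sharpness and what remains open.

## 2. Notation and definitions

For $X\subseteq V(G)$, let $d(X)$ be the sum of the degrees of the vertices of $X$. If $X$ is independent, then $e(G)=e(G-X)+d(X)$. We write $X+v$ and $X-v$ for adding and deleting a vertex. A *$(p_1,\dots,p_j)$-packing* is a family of disjoint independent sets, called *classes*, of sizes $p_1,\dots,p_j$. A vertex in no class is *free*.

The next notions come from [7]. Given disjoint vertex sets, a vertex is *movable* to one of them if it lies outside that set and has no neighbor in it. The *auxiliary digraph* has an arc $UU'$ whenever some vertex of $U$ is movable to $U'$. To *shift* along a directed path is to move one such vertex along each of its arcs.

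Suppose that the sets are independent and that one of them is designated the *target*. A class is *accessible* if there is a directed path, possibly trivial, from it to the target. When at least two classes are accessible, an accessible class $W$ at maximum distance from the target is called *terminal*. Every other accessible class then has a path to the target that avoids $W$. A vertex of $W$ is *blocked* if it has a neighbor in every other accessible class.

**Lemma 2.1.** *Let $A$ be the union of the accessible classes and let $u\notin A$. Suppose that $u$ is movable to an accessible class, or that $u$ has exactly one neighbor in a terminal class $W$ and this neighbor is not blocked. Then $A+u$ can be recolored so that the target gains one vertex and the other accessible classes keep their sizes.*

*Proof.* In the first case, add $u$ to that class and shift. In the second case, let $u$ replace its neighbor in $W$, move the neighbor to another accessible class, and shift along a path avoiding $W$. ∎

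For positive integers $k,m,s$, put
$$\tau_m(k,s)=\bar t_{mk+s,m},\qquad \tau(k,s)=\min_{m\ge1}\tau_m(k,s).$$
Adding one vertex, or one vertex to each clique, gives
$$\tau_m(k,s)-\tau_m(k,s-1)=k+\Big\lfloor\frac{s-1}m\Big\rfloor,\qquad \tau_m(k,s)-\tau_m(k-1,s)=m(k-1)+s. \tag{2.1}$$

**Lemma 2.2.**

*(i) $\tau_m(k,s)\ge(2k-1)s$, with equality if and only if $m(k-1)\le s\le mk$.*

*(ii) $\tau(k,s)\le(2k-1)s+\binom{k-1}2$, and $\tau(k,s)=(2k-1)s$ if $s\ge(k-1)(k-2)$.*

*(iii) $\tau_{m+1}(k,s)\le\tau_m(k,s)$ if $s\ge(m+1)(k-1)$, and $\tau_m(k,s)\le\tau_{m+1}(k,s)$ if $s\le mk$.*

*Proof.* Let $\psi(x)=(x-k)(x-k+1)/2$, so that $\binom{k+x}2=(2k-1)x+\psi(x)$. Then $\tau_m(k,s)-(2k-1)s$ is the minimum of $\sum_{i=1}^m\psi(x_i)$ over all ways to write $s$ as a sum of $m$ nonnegative integers. The minimum is attained by a balanced choice. On the integers, $\psi$ is nonnegative and vanishes exactly at $k-1$ and $k$. This gives (i).

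For the bound in (ii), take all parts equal to $k$ except for one part between $1$ and $k$. If $k\ge2$ and $s\ge(k-1)(k-2)$, then $m=\lfloor s/(k-1)\rfloor$ gives equality in (i). For $k=1$, take $m=s$.

For (iii), start from a balanced choice. In the first case, split off a new part equal to $k-1$ while keeping all parts at least $k-1$. In the second case, distribute one of the $m+1$ parts among the others while keeping all parts at most $k$. Neither operation increases the sum. ∎

**Lemma 2.3.** *Let $k\ge2$ and $m=\lfloor(s-1)/(k-1)\rfloor$. Then $\tau(k,s)=\tau_i(k,s)$ for some $i\le m+1$, and*

*(i) $\tau(k,s)-\tau(k-1,s)\le(m+1)(k-1)+s$;*

*(ii) $\tau(k,s)-\tau(k,s-1)\le k+\lfloor(s-1)/\max\{m,1\}\rfloor$ if $s\ge2$;*

*(iii) $\tau(k,s)-\tau(k-1,s-1)\le(m+3)(k-1)+s-1$ if $m\ge1$.*

*Proof.* We have $m(k-1)\le s-1<(m+1)(k-1)$. By Lemma 2.2(iii), the minima defining $\tau(k,s)$ and $\tau(k-1,s)$ are attained at indices $i\le m+1$, and the one defining $\tau(k,s-1)$ at an index $i\ge m$. For $m\ge1$, the one defining $\tau(k-1,s-1)$ is attained at some $i\in\{m,m+1\}$.

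Each difference is at most the corresponding difference of $\tau_i$, where $i$ is optimal for the subtracted term. So (2.1) gives (i) and (ii). In (iii) it gives $(i+1)(k-1)+s+\lfloor(s-1)/i\rfloor$. The last term is less than $k-1$ for $i=m+1$, and less than $2(k-1)$ for $i=m$. ∎

## 3. Adding one clique

In this section we prove Theorem 5. Here a *packing* without further specification is a $(p_1,\dots,p_{k-1})$-packing. The following lemma handles large $s$.

**Lemma 3.1.** *Let $p_1,\dots,p_{k-1}\ge p\ge2$ and $t\ge k-1$. Suppose that $G$ has a packing with more than $(p-1)(t+1)$ free vertices, but no $(p_1,\dots,p_{k-1},p)$-packing. Then some vertex of degree at least $k+t$ is free in some packing.*

*Proof.* We use induction on $k$. Choose a packing and an independent set $T$ of free vertices with $|T|$ maximum, and let $S$ be the set of the other free vertices. Then $|T|\le p-1$ and $|S|>(p-1)t$.

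Form the auxiliary digraph on $S$ and the $k-1$ classes. Suppose that $r$ classes are reachable from $S$, and let $R$ be the union of $S$ and these classes. Every vertex of $R$ has a neighbor in each unreachable class. It also has a neighbor in $T$, since otherwise a shift would enlarge $T$.

If $r=k-1$, which includes the case $k=1$, then $d(T)\ge|S|+(k-1)p>(p-1)(t+k-1)$. So some vertex of $T$ has degree at least $k+t$.

If $r\le k-2$, apply the induction hypothesis to $G[R]$, its $r$ classes and $t-1\ge r$. This is allowed because the unreachable classes extend every packing of these $r$ sizes in $G[R]$ to a packing of $G$. We obtain a free vertex with at least $r+t$ neighbors in $R$. It has at least $(k-1-r)+1$ further neighbors outside $R$. ∎

*Proof of Theorem 5.* We use induction on $n$. The case $k=1$ follows from Theorem 1 and Lemma 2.2(i), so let $k\ge2$.

If $s>(p-1)(k-1)$, delete the vertex given by Lemma 3.1 with $t=\lfloor(s-1)/(p-1)\rfloor$. By induction, (2.1) and Lemma 2.2(i),
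$$e(G)\ge\tau_{p-1}(k,s-1)+k+t=\tau_{p-1}(k,s)\ge(2k-1)s.$$
The two bounds of the theorem coincide when $s=(p-1)(k-1)$. Hence we may assume that $s\le(p-1)(k-1)$ and $e(G)<(2k-1)s$, and seek a contradiction.

Apply the induction hypothesis after deleting a free vertex or a class. In every packing this gives
$$d(v)\le2k-2\ \text{ for each free vertex } v,\qquad d(U)<2s\ \text{ for each class } U. \tag{3.1}$$
(For $s=1$ the first bound holds because $e(G)\le 2k-2$.)

Choose a packing $V_1,\dots,V_{k-1}$ and an independent set $T$ of free vertices so that $|T|$ is maximum and, subject to this, $d(T)$ is minimum. Let $S$ be the set of the remaining vertices. Then $|T|\le p-1$ and $|S|\ge s$. We now regard $T$ as a $k$th class. Call $\mathcal C\subseteq\{V_1,\dots,V_{k-1}\}$ *closed* if every vertex of $S\cup\bigcup\mathcal C$ has a neighbor in every class outside $\mathcal C$, including $T$.

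**Claim 3.2.**

*(i) If $\mathcal C$ is closed and $v\in S\cup\bigcup\mathcal C$, then $G[S\cup\bigcup\mathcal C]-v$ has disjoint independent sets with the same sizes as the classes in $\mathcal C$.*

*(ii) Every vertex outside $T$ has a neighbor in $T$.*

*Proof.* We prove (i) by induction on $|\mathcal C|$, and then (ii) by the same argument. If (i) fails, then $v\in U$ for some $U\in\mathcal C$. In this case form the auxiliary digraph on $\mathcal C$, with $U$ replaced by the target $U-v$. For (ii), form it on all $k$ classes, with target $T$.

Let $a$ be the number of accessible classes and let $\mathcal B$ be the family of inaccessible classes of the digraph. Put $b=|\mathcal B|$ and $B=S\cup\bigcup\mathcal B$, so that $|B|\ge s+bp$. Let $c=k-a-b$ be the number of classes outside the digraph.

In both settings the target cannot gain a vertex while the other classes keep their sizes. In (i) this is our assumption (the vertex $v$ is not available), and in (ii) it follows from the maximality of $|T|$. By Lemma 2.1, no vertex of $S$ is movable to an accessible class. Hence $\mathcal B$ is closed, and we may apply (i) to it.

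Suppose that $a=1$. In the setting of (ii) we are done. In the setting of (i),
$$d(U)\ge|B|+cp\ge s+(k-1)p\ge2s,$$
contrary to (3.1).

Suppose that $a\ge2$, and let $W$ be terminal. Let $Z$ consist of the vertices of $W$ that are the only neighbor in $W$ of some vertex of $B$, and put $j=|Z|$. Let $z\in Z$ be the only neighbor in $W$ of $u\in B$. By (i), the classes of $\mathcal B$ can be rebuilt inside $B-u$. So $z$ is blocked, by Lemma 2.1. Also, replacing $z$ by $u$ gives a packing of $G$ in which $z$ is free, so $d(z)\le2k-2$.

Every vertex of $W$ has a neighbor in each of the $c$ outside classes. Thus $z$ has at most $2k-2-c-(a-1)$ neighbors in $B$. Every vertex of $B$ has a neighbor in $W$, and it has at least two unless it has a neighbor in $Z$. If $j\ge p$, then
$$d(W)\ge cp+j(a-1)+|B|\ge s+(k-1)p\ge2s.$$
If $j<p$, then
$$d(W)\ge cp+j(a-1)+2|B|-j(2k-1-c-a)\ge2s+(p-j)(c+2b)\ge2s.$$
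Both contradict (3.1). ∎

By Claim 3.2(ii), the family $\{V_1,\dots,V_{k-1}\}$ is closed. Let $C$ be its union and put $K=2k-2$. For $y\in T$, let $\pi(y)$ be the number of vertices $u\in C$ whose only neighbor in $T$ is $y$. For each such $u$, Claim 3.2(i) gives a packing that avoids $T+u$. In that packing $T-y+u$ is an independent set of free vertices, so $d(u)\ge d(y)$ by the choice of $T$.

Counting the edges at $T$ gives
$$\sum_{y\in T}\big(d(y)+\pi(y)\big)\ge|S|+2|C|\ge s+pK.$$
Since $\pi(y)\le d(y)\le K$, we have $\pi(y)d(y)\ge K(\pi(y)+d(y)-K)$. Therefore
$$\sum_{i=1}^{k-1}d(V_i)\ge\sum_{y\in T}\pi(y)d(y)\ge K(s+pK-|T|K)\ge2(k-1)s.$$
This contradicts (3.1) and proves Theorem 5. ∎

## 4. Helpful theorems

The main tool for small $s$ is a sufficient condition in terms of degree sums.

**Theorem 6.** *Let $k,s\ge1$ and $m\ge0$ be integers with $s\ge m(k-1)$, and let $p_1,\dots,p_k\ge m+2$. Let $G$ have $p_1+\dots+p_k+s-1$ vertices and maximum degree $\Delta$. Suppose that*
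$$m(\Delta-k+1)<s \tag{4.1}$$
*and that every independent set $I$ with $|I|\le\max_i p_i$ satisfies*
$$d(I)<(m+1)(k-1)+s. \tag{4.2}$$
*Then $G$ has a $(p_1,\dots,p_k)$-packing.*

*Proof.* Take a counterexample with $k$ minimum and then with $e(G)$ minimum. Clearly $G$ has an edge. A *near-packing* is a family of $k$ disjoint independent sets of the required sizes, except that one of them, the target, is one vertex short. It has exactly $s$ free vertices.

Deleting all edges at a non-isolated vertex $x$ preserves (4.1) and (4.2). So the resulting graph has a $(p_1,\dots,p_k)$-packing, which must use $x$. Removing $x$ from its class shows that
$$\text{every non-isolated vertex is free in some near-packing of } G. \tag{4.3}$$

Consider any near-packing, with target $T$. Let $a$ be the number of accessible classes, let $A$ be their union, and put $b=k-a$ and $B=V(G)\setminus A$. Then $|B|\ge s+(m+2)b$. By Lemma 2.1, every vertex of $B$ has a neighbor in every accessible class. If $a=1$, then $d(T)\ge|B|$ contradicts (4.2). So $a\ge2$.

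**Claim 4.1.** *For each $u\in B$, the graph $G[B]-u$ has disjoint independent sets with the same sizes as the $b$ inaccessible classes.*

*Proof.* Let $b\ge1$. We check the hypotheses for $G[B]-u$ with $b$ in place of $k$. Every degree drops by at least $a$. This gives (4.1), and it gives (4.2) for sets with at least $m+1$ vertices. A set with at most $m$ vertices has new degree sum at most $m(\Delta-a)<m(b-1)+s$. Now use the minimality of $k$. ∎

Let $W$ be a terminal class, let $Z$ be its set of blocked vertices, and put $L=W\setminus Z$ and $j=|Z|$. Let $N$ be the set of vertices of $B$ with no neighbor in $Z$, and put $\nu=|N|$. Let $\eta$ be the number of edges between $L$ and $A\setminus W$. By Claim 4.1 and Lemma 2.1, each vertex of $N$ has at least two neighbors in $L$. Hence
$$d(Z)\ge j(a-1)+|B|-\nu,\qquad d(L)\ge2\nu+\eta. \tag{4.4}$$
Applying (4.2) to $W$ gives
$$j(a-1)+b+\nu+\eta<(m+1)(a-1). \tag{4.5}$$
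In particular $j\le m$.

If $j=0$, then $\nu=|B|\ge s+2b$. If $j\ge1$, then by (4.1) each blocked vertex has at most $\Delta-a+1<s/m+b$ neighbors in $B$, so $\nu>(m-j)s/m+2b$. Since $s\ge m(k-1)$, in both cases
$$\nu>0\quad\text{and}\quad\nu\ge(m-j)(a-1)+2b. \tag{4.6}$$
Substituting this in (4.5), we get
$$3b+\eta<a-1. \tag{4.7}$$
Consequently, in *every* near-packing more than $\frac34(k-1)$ classes other than the target are accessible. A free vertex has a neighbor in each of them. By (4.3),
$$\text{every non-isolated vertex has degree greater than } \tfrac34(k-1). \tag{4.8}$$

**Claim 4.2.** *Each vertex of $N$ has at least three neighbors in $L$.*

*Proof.* Suppose that $u\in N$ has exactly two neighbors $x,y$ in $L$. Move $x$ to another accessible class and shift along a path avoiding $W$, so that $T$ reaches its full size. Replace $W$ by $W-x-y+u$, and rebuild the inaccessible classes in $B-u$ using Claim 4.1.

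We obtain a near-packing with target $W-x-y+u$ in which $y$ is free. So $y$ has neighbors in more than $\frac34(k-1)$ of its other classes. At most $b$ of these classes lie in $B$, and the rest lie in $(A\setminus W)+x$. As $x$ and $y$ are nonadjacent, $y$ has more than $\frac34(k-1)-b$ neighbors in $A\setminus W$. By symmetry, so does $x$. Thus $\eta>\frac32(k-1)-2b$, contrary to (4.7). ∎

If $j<m$, then Claim 4.2, (4.4) and (4.6) give
$$d(W)\ge j(a-1)+|B|+2\nu\ge(m+1)(a-1)+|B|\ge(m+1)(k-1)+s.$$
If $j=m$, pick two non-isolated vertices of $L$; they exist because $\nu>0$. By Claim 4.2, the rest of $L$ receives at least $\nu$ edges from $N$. So $d(L)\ge\nu+\frac32(k-1)$ by (4.8), and
$$d(W)\ge m(a-1)+|B|+\tfrac32(k-1)\ge(m+1)(k-1)+s.$$
Both contradict (4.2). ∎

Induction on the number of cliques will bound $d(I)$ only for sets of full size. The next lemma lets us pass to smaller sets.

**Lemma 4.3.** *Let $G$ be an $n$-vertex graph with an independent $p$-set. Suppose that for every independent $p$-set $I$ and every $u\notin I$, fewer than $n-p$ edges meet $I+u$. Then every independent set with at most $p$ vertices lies in an independent $p$-set.*

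*Proof.* Let $J$ be a minimal set for which this fails, and let $u\in J$. Choose an independent $p$-set $I\supseteq J-u$ containing as few neighbors of $u$ as possible. Then $u\notin I$. Moreover, $u$ has a neighbor $x\in I$, since otherwise $u$ could replace a vertex of $I\setminus J$. Note that $x\notin J$.

If some $w\notin I+u$ had no neighbor in $I-x+u$, then $I-x+w$ would be a better choice than $I$. So each of the $n-p-1$ vertices outside $I+u$ has a neighbor in $I+u$. Together with $ux$, this gives $n-p$ edges meeting $I+u$, a contradiction. ∎

**Lemma 4.4.** *Let $Y$ be a set of $s$ vertices in an $n$-vertex graph $G$. If no vertex of $Y$ lies in an independent $p$-set, then $e(G)\ge sn-(p-1)\binom{s+1}2$.*

*Proof.* We use induction on $s$, the case $s=0$ being trivial. Take $y\in Y$ and a maximal independent set $T$ of $G-(Y-y)$ containing $y$. Then $t=|T|\le p-1$.

Each of the $n-s-t+1$ vertices outside $T\cup Y$ has a neighbor in $T$. Each vertex of $Y-y$ has at least $t-p+2$ neighbors in $T$; this is trivial unless $t=p-1$, and then it follows from the hypothesis. Applying induction to $G-T$, we get
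$$\begin{aligned}e(G)&\ge(n-s-t+1)+(s-1)(t-p+2)+(s-1)(n-t)-(p-1)\tbinom s2\\&=sn-t-(p-1)(s-1)-(p-1)\tbinom s2\ \ge\ sn-(p-1)\tbinom{s+1}2.\qquad∎\end{aligned}$$

## 5. Proof of Theorem 3

For part (b) we sharpen Theorem 5.

**Lemma 5.1.** *If $p\ge2k$ in Theorem 5, then $e(G)\ge\tau(k,s)$.*

*Proof.* Order the sizes as $p_1\ge\dots\ge p_k=p$ and use induction on $n$. By Theorem 5 and Lemma 2.2(ii), we may assume that $s<(k-1)(k-2)$. So $k\ge3$ and $m=\lfloor(s-1)/(k-1)\rfloor\le k-3$. Suppose that $e(G)<\tau(k,s)$.

Put $h=\lfloor k/2\rfloor$, and call a $(p_1,\dots,p_h)$-packing *short*. For $h\le i\le k-2$ we have
$$(2i-1)p-2s\ge2k(2i+1-k)+2(k-2)\ge2(k-2)(2i+2-k).$$
The positive integers $2(k-1-i)$ and $2i+2-k$ have sum $k$, so their product is at least $k-1$. Hence
$$(k-1-i)\big((2i-1)p-2s\big)\ge(k-1)(k-2). \tag{5.1}$$

Let $W$ be a class of a short packing. We claim that $e(G-W)\ge\tau(k-1,s)$. List the other $k-1$ sizes in nonincreasing order, and let $i$ be the least index such that $G-W$ has no packing with the first $i$ of them. Then $h\le i\le k-1$. If $i=k-1$, use induction. Otherwise Theorem 5, (5.1) and Lemma 2.2(ii) give
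$$e(G-W)\ge(2i-1)\big(s+(k-1-i)p\big)\ge(2k-3)s+(k-1)(k-2)\ge\tau(k-1,s).$$

Similarly, if $s\ge2$ and $v$ is free in a short packing, then $e(G-v)\ge\tau(k,s-1)$. Here the least index is $i+1$ for some $h\le i\le k-1$. For $i=k-1$ we use induction, and for $i\le k-2$ we get
$$e(G-v)\ge(2i+1)\big(s-1+(k-1-i)p\big)\ge(2k-1)(s-1)+(k-1)(k-2).$$

By Lemma 2.3, every class $W$ and every free vertex $v$ of a short packing therefore satisfy
$$d(W)<(m+1)(k-1)+s,\qquad d(v)<D. \tag{5.2}$$
Here $D=k+\lfloor(s-1)/\max\{m,1\}\rfloor\le3(k-1)$ if $s\ge2$. If $s=1$, we take $D=\binom{k+1}2=\tau_1(k,1)>e(G)$. In both cases $(m+1)(k-1)+D<k^2$.

A short packing has at least $s-1+k^2$ free vertices. So for every class $W$ and every free vertex $u$, there is another free vertex with no neighbor in $W+u$. It can replace any vertex of $W$. In particular, every vertex of $G$ is free in some short packing, and (5.2) gives (4.1).

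Now let $I$ be independent with $|I|\le p_1$. Choose a short packing whose first class $V_1$ meets $I$ in as many vertices as possible. Suppose that $u\in I\setminus V_1$. Make $u$ free without changing $V_1$. Replace the neighbors of $u$ in $V_1$, one at a time, by non-neighbors of $u$. Then let $u$ replace a vertex of $V_1\setminus I$. This increases $|V_1\cap I|$, a contradiction.

Thus $I\subseteq V_1$, and (5.2) gives (4.2). By Theorem 6, $G$ has a $(p_1,\dots,p_k)$-packing, a contradiction. ∎

*Proof of Theorem 3.* For $1\le m<p_1$, add $n-N_m$ isolated vertices to $\overline T_{N_m,m}$. An independent $p_i$-set uses at least $p_i-m$ of the added vertices, and $n-N_m<\sum_i\max\{p_i-m,0\}$. So this graph has no $(p_1,\dots,p_k)$-packing, which proves the upper bound.

Let $G$ be any $n$-vertex graph with no such packing. Let $j$ be the least index for which $G$ has no $(p_1,\dots,p_j)$-packing, and put $s'=n-p_1-\dots-p_j+1\ge s$. For $m<p_j$ we have $mj+s'\ge N_m$, and hence $\tau_m(j,s')\ge f$.

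If $s'\ge(p_j-1)(j-1)$, then Theorem 5 gives $e(G)\ge\tau_{p_j-1}(j,s')\ge f$. Otherwise, by Lemma 2.2(iii), $\tau(j,s')$ is attained at an index less than $p_j$, so $\tau(j,s')\ge f$. Theorem 5 and Lemma 2.2(ii) then give
$$e(G)\ge(2j-1)s'\ge\tau(j,s')-\binom{j-1}2\ge f-\binom{k-1}2.$$
In case (a) we have $s'\ge(j-1)(j-2)$, so $(2j-1)s'=\tau(j,s')\ge f$. In case (b), Lemma 5.1 gives $e(G)\ge\tau(j,s')\ge f$. ∎

## 6. Proof of Theorem 4

With $p$ fixed and $n=kp+s-1$, write
$$\beta(k,s)=\bar t_{n,p-1}-\binom{2k-1}2,\qquad\gamma(k,s)=sn-(p-1)\binom{s+1}2.$$

We begin with the constructions. The numbers $\tau_m(k,s)$ were realized in Section 5.

If $n>(2k-2)(p-1)$, choose a set $X$ of $2k-1$ vertices in one clique of $\overline T_{n,p-1}$ and delete the edges inside $X$. Every independent $p$-set has at least two vertices in $X$, so there are no $k$ disjoint ones. This graph has $\beta(k,s)$ edges.

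If $n\ge(p-1)s$, take $p-1$ disjoint copies of $K_s$, add $n-(p-1)s$ new vertices, and join them completely to the first copy. No vertex of that copy lies in an independent $p$-set, and only $kp-1$ vertices remain. This graph has $\gamma(k,s)$ edges.

For $p=2$ the lower bound is Theorem 2, so let $p\ge3$. Let $g(k,s)$ be the minimum of the following numbers:

- $\tau_1(k,s),\dots,\tau_{p-1}(k,s)$;
- $\beta(k,s)$, included only if $s>(p-2)k$;
- $\gamma(k,s)$, included only if $s<k$.

All of them occur in the list of Theorem 4. So it suffices to prove, by induction on $n$, that an $n$-vertex graph $G$ with no $k$ disjoint independent $p$-sets has at least $g(k,s)$ edges.

Suppose first that $s\ge(p-1)(k-1)$. Let $j\le k$ be least such that $G$ has no $j$ disjoint independent $p$-sets. Theorem 5 gives
$$e(G)\ge\bar t_{n-j+1,p-1}\ge\bar t_{n-k+1,p-1}=\tau_{p-1}(k,s).$$

So we may assume that $s<(p-1)(k-1)$ and $e(G)<g(k,s)$. Then $k\ge2$ and $m=\lfloor(s-1)/(k-1)\rfloor\le p-2$. By Lemma 2.3, $g(k,s)\le\tau(k,s)$. By Theorem 1, $G$ has an independent $p$-set.

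We record one more comparison:
$$g(k,s)\le\beta(k,s)\quad\text{if } m=p-2. \tag{6.1}$$
This holds by definition if $s>(p-2)k$. Otherwise $(2k-1)(p-1)<n<2k(p-1)$. Then $\overline T_{n,p-1}$ has a component of order $2k-1$, and so $\beta(k,s)=\tau_{p-2}(k,s)$.

**Claim 6.1.** *Every independent $p$-set $I$ satisfies $d(I)<(m+1)(k-1)+s$.*

*Proof.* By induction, $d(I)<g(k,s)-g(k-1,s)$. If $g(k-1,s)$ is attained by some $\tau_i$, apply Lemma 2.3(i).

If it is attained by $\beta$, then $s>(p-2)(k-1)$, so $m=p-2$. Since $n-1<(2k-1)(p-1)+k-2$, we have $\lfloor\frac{n-1}{p-1}\rfloor\le3(k-1)$. By (6.1),
$$d(I)<\beta(k,s)-\beta(k-1,s)=(p-4)(k-1)+s+\Big\lfloor\frac{n-1}{p-1}\Big\rfloor\le(p-1)(k-1)+s.$$

If it is attained by $\gamma$, put $\ell=k-1$. Then $s<\ell$, $m=0$ and $d(I)<\gamma(k,s)-\gamma(\ell,s)=sp$. It remains to show that $sp\le\ell+s$. Note that $2\gamma(\ell,s)=sp(2\ell-s-1)+3s^2-s$. So $sp\ge\ell+s+1$ would give
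$$2\gamma(\ell,s)-2\tau_1(\ell,s)\ge(\ell+2)(\ell-s)+s^2-1>0,$$
contradicting the assumption that $\gamma$ attains $g(\ell,s)$. ∎

In each of the following cases we verify the hypotheses of Theorem 6, and so find $k$ disjoint independent $p$-sets in $G$.

**Case 1:** $m=0$, that is, $s\le k-1$. Let $Y$ be the set of vertices lying in no independent $p$-set. Since $e(G)<\gamma(k,s)$, Lemma 4.4 shows that $s'=s-|Y|\ge1$. The graph $G'=G-Y$ has $n'=kp+s'-1$ vertices.

Each vertex of $Y$ has a neighbor in every independent $p$-set. So by Claim 6.1, every independent $p$-set has degree sum at most $k+s'-2$ in $G'$. Every vertex of $G'$ lies in such a set, so $\Delta(G')\le k+s'-2$.

Thus an independent $p$-set and one further vertex meet at most $2(k+s'-2)<3(k-1)+s'-1\le n'-p$ edges of $G'$. By Lemma 4.3, $G'$ satisfies (4.2) with $m=0$ and with $s'$ in place of $s$. Condition (4.1) is trivial, so Theorem 6 applies to $G'$.

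In the remaining cases $s\ge k$. Hence $\gamma$ occurs in $g(k,s-1)$ only if $s=k$. Even then it can be ignored, because
$$\gamma(k,k-1)=(k-1)\Big(\frac{k(p+3)}2-2\Big)\ge(k-1)(2k-1)=\tau_1(k,k-1).$$

**Case 2:** $1\le m\le p-3$. Now $k\le s\le(p-2)(k-1)$, so $g(k,s-1)\ge\tau(k,s-1)$ and $g(k-1,s-1)\ge\tau(k-1,s-1)$.

Delete a vertex of maximum degree. Induction and Lemma 2.3(ii) give $\Delta(G)<k+\lfloor(s-1)/m\rfloor$, which implies (4.1).

Next delete an independent $p$-set $I$ and a vertex $u\notin I$. By induction and Lemma 2.3(iii), the number of edges meeting $I+u$ is less than
$$(m+3)(k-1)+s-1\le p(k-1)+s-1=n-p.$$
Lemma 4.3 and Claim 6.1 now give (4.2).

**Case 3:** $m=p-2$. For $i\le p-2$ we have
$$\tau_i(k,s-1)\ge\tau_{p-2}(k,s-1)\ge\beta(k,s-1).$$
The first inequality is Lemma 2.2(iii). The second holds because adding a component $K_{2k-1}$ to $\overline T_{n-2k,p-2}$ gives a union of $p-1$ cliques on $n-1$ vertices.

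So $g(k,s-1)\ge\min\{\beta(k,s-1),\tau_{p-1}(k,s-1)\}$. Deleting a vertex of maximum degree and using induction, (6.1) and (2.1), we obtain
$$\Delta(G)<\max\Big\{\Big\lfloor\frac{n-1}{p-1}\Big\rfloor,\Big\lfloor\frac{n-k}{p-1}\Big\rfloor\Big\}.$$
Thus $(p-1)(\Delta(G)+1)\le n-1$. It follows that every maximal independent set has at least $p$ vertices, so Claim 6.1 gives (4.2). Finally, $n-1\ge(2k-1)(p-1)$, and therefore
$$(p-2)(\Delta(G)+1)\le n-1-\frac{n-1}{p-1}\le n-2k=(p-2)k+s-1.$$
This is (4.1), and the proof of Theorem 4 is complete. ∎

## 7. Concluding remarks

The bound on $s$ in Theorem 3(a) cannot be lowered for any $k\ge3$. Let $p_1=\dots=p_k=k-1$ and $n=2k(k-2)$, so that $s=(k-1)(k-2)-1$. The construction for $\beta$ in Section 6 is then $(k-3)K_{2k}\cup K_{1,2k-1}$, which has $(2k-1)s$ edges. No integer $m$ satisfies $m(k-1)\le s\le mk$, so $f>(2k-1)s$ by Lemma 2.2(i).

The error term in Theorem 3 is attained when all $p_i=2$ and $n=2k$. In that case $f=\binom{k+1}2$, while the star $K_{1,2k-1}$ has $f-\binom{k-1}2$ edges.

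Our results leave two questions open. First, we have not classified the extremal graphs, as [8] does for three cliques. Second, when the sizes are not all equal, $p_k<2k$ and $s<(k-1)(k-2)$, Theorem 3 gives the Turán number only to within $\binom{k-1}2$. We expect the following, which would be best possible by the first example above.

**Conjecture.** *In Theorem 3(b), the condition $p_k\ge2k$ can be replaced by $p_k\ge k$.*
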